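# Spectra of Pencils in Tracial Spectral Decomposition Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lidskiĭ's theorem restricts the way in which the spectrum of $X+tY$ can move with $t$. We determine all possible motions when $X$ and $Y$ are self-adjoint elements of von Neumann algebras with a finite trace, which furnish spectral decomposition systems of infinite rank. The main result is an infinite-degree form of the Lax conjecture. A curve of spectra comes from an operator pencil if and only if its logarithmic potential has a plurisubharmonic extension with the natural growth, and if and only if it is a limit of spectra of real symmetric matrix pencils. The same holds for operator polynomials of any degree. Thus Connes' embedding problem, whose answer is negative in general, has a positive answer for the spectra of the linear combinations of two self-adjoint operators. We show that the answer is negative for three. As an application, every closed spectral relation for real symmetric pencils passes to all tracial von Neumann algebras.

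## 1 Introduction

Many properties of a function that matter in optimization, such as convexity, smoothness, and self-concordance, are tested along lines. A spectral function has the form $\varphi\circ\gamma$, where $\gamma$ assigns to an element its spectrum. Its behavior along lines is therefore governed by the curves
$$t\mapsto\gamma(X+tY).\tag{1.1}$$
Bùi, Bùi, and Clason introduced spectral decomposition systems [5] to treat such functions in many settings at once. In [6] they derived from their subdifferential calculus a Lidskiĭ theorem, that is, a bound on the increments of (1.1), for Euclidean systems with a finite symmetry set. For matrices, this bound is one of many constraints on (1.1). Others are Horn's inequalities, Stahl's solution of the Bessis–Moussa–Villani conjecture [20], and Heinävaara's theorems on trace functions [12]. Two questions lie behind any attempt to unify such results:

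1. Which curves are of the form (1.1)?
2. Can a general spectral setting produce curves that real symmetric matrices cannot?

When the spectrum consists of the roots of a characteristic polynomial, both are answered by the Lax conjecture, proved by Helton and Vinnikov [13, 17] and extended to polynomial curves by Hanselka [11]. The only constraint is then hyperbolicity, and real symmetric matrices produce everything. Gurvits [10] used this to transfer Lidskiĭ's theorem to hyperbolic polynomials.

In infinite rank, the natural setting is a von Neumann algebra with a trace. There is no characteristic polynomial, and operators cannot in general be approximated by matrices, since Connes' embedding problem has a negative answer [15]. Matrix inequalities have therefore had to be proved anew, one at a time. The closest earlier result is that of Bercovici, Collins, Dykema, Li, and Timotin [1], who established Horn's inequalities in every finite factor by developing a Schubert calculus there. It concerns the three spectra $\gamma(X)$, $\gamma(Y)$, and $\gamma(X+Y)$.

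This paper answers both questions for tracial von Neumann algebras. We characterize the curves (1.1), and their analogues of higher degree, by a hyperbolicity condition, and we prove that all of them are limits of curves produced by real symmetric matrices. To our knowledge, both statements are new. The restriction to two operators is sharp: there are three self-adjoint operators whose linear combinations have spectra that cannot be simultaneously approximated in this way.

The argument never approximates the operators themselves. It retains only the Fuglede–Kadison determinant of the pencil, whose logarithm is plurisubharmonic [4]. We approximate this function by means of polynomials, following the $\bar\partial$ method of Duval and Sibony [8]. We then turn the polynomials into matrix functions with positive imaginary part, by a similarity of the kind used in spectral Nevanlinna–Pick interpolation [2]. Positivity finally forces these matrix functions to be nearly affine, because their traces are.

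Section 2 introduces the setting and the notion of hyperbolicity. Section 3 constructs the matrix functions. Section 4 contains the main result (Theorem 4.2), its form for pencils (Corollary 4.3), and the failure for three operators (Theorem 4.6). Section 5 draws the consequences for perturbation inequalities.

## 2 Tracial spectral decomposition systems

A *tracial algebra* is a von Neumann algebra $\mathcal M$ with a faithful normal tracial state, always denoted by $\operatorname{tr}$. In particular, $\operatorname{tr}$ is the normalized trace on matrices. We write $\|T\|_p=(\operatorname{tr}|T|^p)^{1/p}$ and $\operatorname{Im}T=(T-T^*)/(2i)$, while $\|T\|$ is the operator norm. The open unit disc is $\mathbb D$, and the open upper half-plane is $\mathbb C_+$.

A *matrix ultraproduct* is the tracial ultraproduct of a sequence of full matrix algebras along a free ultrafilter. Its nonzero corners, with the normalized trace, are again matrix ultraproducts, and its unitaries are represented by sequences of unitary matrices.

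### 2.1 Definitions

The *distribution* of a self-adjoint $X\in\mathcal M$ is the probability measure on $\mathbb R$ that integrates every continuous $f$ to $\operatorname{tr}f(X)$. We denote by $\gamma(X)$ the nonincreasing right-continuous function on $(0,1)$ with this distribution. For a matrix, it is the step function that lists the eigenvalues.

When $\mathcal M$ is a $\mathrm{II}_1$ factor, $\gamma$ is the spectral mapping of a system satisfying the axioms of [6], read in Hilbert spaces. The ambient space is the self-adjoint part of $L^2(\mathcal M)$ and the reduced space is $L^2(0,1)$. The symmetries are the measure-preserving maps of $(0,1)$, and the embedding operators are induced by the trace-preserving $*$-homomorphisms $L^\infty(0,1)\to\mathcal M$. The proofs below do not depend on this interpretation.

**Definition 2.1 (spectrally matricial tuple).** A tuple $(X_1,\dots,X_d)$ of self-adjoint elements of a tracial algebra is *spectrally matricial* if there are tuples $(A_{1,n},\dots,A_{d,n})$ of real symmetric $N_n\times N_n$ matrices, uniformly bounded in norm, with the following property. For every $c\in\mathbb R^d$, the distribution of $\sum_jc_jA_{j,n}$ converges weakly to that of $\sum_jc_jX_j$.

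The following notions replace the roots of a polynomial depending on a parameter. In pluripotential theory, the first describes the slices of a horizontal closed positive current.

**Definition 2.2 (analytic family).** Let $\Omega\subset\mathbb C$ be open. A family $(\mu_z)_{z\in\Omega}$ of probability measures on $\mathbb C$ is *analytic* if the supports are bounded locally uniformly in $z$ and the potential
$$u(z,w)=\int\log|w-\zeta|\,d\mu_z(\zeta)$$
is plurisubharmonic on $\Omega\times\mathbb C$.

**Definition 2.3 (hyperbolic family).** Let $k\ge1$ be an integer. An analytic family $(\mu_z)_{z\in\mathbb C}$ is *hyperbolic of order $k$* if the following hold:

- **[A]** For every $t\in\mathbb R$, the measure $\mu_t$ is supported in $\mathbb R$.
- **[B]** There is $R>0$ such that each $\mu_z$ is supported in $\{|\zeta|\le R(1+|z|)^k\}$.

### 2.2 Examples

**Example 2.4 (hyperbolic polynomials).** Let $p(z,w)=w^N+\sum_{j=1}^Na_j(z)w^{N-j}$, where $a_j$ is a polynomial of degree at most $kj$. Suppose that $p(t,\cdot)$ has only real roots for $t\in\mathbb R$. The normalized root-counting measures of $p(z,\cdot)$ form a hyperbolic family of order $k$, with potential $N^{-1}\log|p|$. For $k=1$, these polynomials are the dehomogenized ternary forms of the Lax conjecture.

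**Example 2.5 (operator polynomials).** Let $X_0,\dots,X_k$ be self-adjoint elements of a tracial algebra, and set $L(z)=\sum_jz^jX_j$. The distributions of $L(t)$, $t\in\mathbb R$, extend to a hyperbolic family of order $k$.

*Proof.* By [4], every $T\in\mathcal M$ has a unique probability measure $\mu$, supported in its spectrum, such that
$$\operatorname{tr}\log|w-T|=\int\log|w-\zeta|\,d\mu(\zeta)\qquad(w\in\mathbb C).$$
This is the Brown measure of $T$, and it equals the distribution when $T$ is self-adjoint. Let $\mu_z$ be the Brown measure of $L(z)$. Properties [A] and [B] are immediate.

Plurisubharmonicity is also due to Brown, and we recall the reason. For a holomorphic $\mathcal M$-valued function $F$ of one variable and $\varepsilon>0$,
$$\partial\bar\partial\operatorname{tr}\log(F^*F+\varepsilon)=\varepsilon\operatorname{tr}\bigl((F^*F+\varepsilon)^{-1}F'^*(FF^*+\varepsilon)^{-1}F'\bigr)\ge0.$$
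Apply this to $F=w-L(z)$ on complex lines. The potential $\operatorname{tr}\log|F|$ is then the decreasing limit of the smooth plurisubharmonic functions $\frac12\operatorname{tr}\log(F^*F+\varepsilon)$. ∎

### 2.3 Fundamental properties

**Proposition 2.6.** *Let $(\mu_z)_{z\in\Omega}$ be an analytic family.*

1. *If $a$ and $b$ are holomorphic on $\Omega$ and $a$ has no zeros, then the images of $\mu_z$ under $\zeta\mapsto a(z)\zeta+b(z)$ form an analytic family.*
2. *Suppose that the supports lie in a fixed closed disc for $z$ in an open set $V$. If $f$ is holomorphic near that disc, then $z\mapsto\int f\,d\mu_z$ is holomorphic on $V$.*
3. *If $\vartheta$ is continuous and subharmonic on $\mathbb C$, then $z\mapsto\int\vartheta\,d\mu_z$ is subharmonic.*

*Proof.* (1): The new potential is $u\bigl(z,(w-b(z))/a(z)\bigr)+\log|a(z)|$.

(2): We may take the disc to be $\{|\zeta|\le\rho\}$. It suffices to treat the moments $m_j(z)=\int\zeta^j\,d\mu_z$. We have $|m_j|\le\rho^j$ and
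$$u(z,w)=\log|w|-\operatorname{Re}\sum_{j\ge1}\frac{m_j(z)}{jw^j}\qquad(z\in V,\ |w|>\rho).\tag{2.1}$$
Fix $r>\rho$ and $a\in\{\pm1,\pm i\}$. Averaging $u(z,re^{i\theta})$ against the nonnegative density $1+\operatorname{Re}(ae^{ij\theta})$ shows that $-\operatorname{Re}(am_j)$ is subharmonic. Hence every $m_j$ is harmonic. In the region (2.1), the function $u$ is thus smooth and $u_{z\bar z}=0$. Since its Levi form is positive semidefinite, $u_{w\bar z}=0$. This means that $\partial_{\bar z}m_j=0$ for all $j$.

(3): Work locally in $z$, and take a large open disc containing the closure of the union of the supports. On this disc, the Riesz decomposition reads $\vartheta(\zeta)=\operatorname{Re}f(\zeta)+\int\log|w-\zeta|\,d\sigma(w)$, with $f$ holomorphic and $\sigma$ a finite positive measure of compact support. Therefore
$$\int\vartheta\,d\mu_z=\operatorname{Re}\int f\,d\mu_z+\int u(z,w)\,d\sigma(w).$$
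The first term is harmonic by (2), and the second is subharmonic. ∎

The next estimate says that the supports leave the real axis at a bounded speed.

**Proposition 2.7.** *Let $(\mu_z)$ be hyperbolic of order $k$. For $z\in\mathbb C_+$ and $\zeta\in\operatorname{supp}\mu_z$,*
$$|\operatorname{Im}\zeta|\le2\cdot3^kR\,(1+|z|)^{k-1}\operatorname{Im}z.$$

*Proof.* Fix $z_0=t_0+iy_0\in\mathbb C_+$, and set $r=1+|z_0|$ and $K=R(3r)^k$. The rectangle
$$Q=\{t_0+x+iy:\ |x|\le r,\ 0\le y\le r\}$$
contains $z_0$. For $z\in Q$, the support of $\mu_z$ lies in $\{|\zeta|\le K\}$. The harmonic polynomial
$$b(t_0+x+iy)=K\Bigl(\frac{2y}r+\frac{x^2-y^2}{r^2}\Bigr)$$
is nonnegative on the bottom side of $Q$ and at least $K$ on the other three sides.

Since $b$ is the imaginary part of a holomorphic polynomial, Proposition 2.6(1) and (3) show that the functions
$$\psi_\pm(z)=\int\max\{\pm\operatorname{Im}\zeta-b(z),\,0\}\,d\mu_z(\zeta)$$
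are subharmonic on $\mathbb C$. They vanish on $\partial Q$, where [A] is used for the bottom side. By the maximum principle, $\psi_\pm(z_0)=0$. Thus $|\operatorname{Im}\zeta|\le b(z_0)\le2Ky_0/r$ on $\operatorname{supp}\mu_{z_0}$. ∎

## 3 Matrix models of analytic families

In this section we show that, as far as holomorphic test functions can tell, an analytic family is a limit of eigenvalue distributions of holomorphic matrix functions. The essential point is to keep control of the location of the eigenvalues, and then of the norms of the matrices. We rely on two classical facts.

**Lemma 3.1.**

1. *(Hörmander [14, Theorem 4.4.2].) Let $U\subset\mathbb C^2$ be open and pseudoconvex, let $\phi$ be plurisubharmonic on $U$, and let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form with $\int_U|\alpha|^2e^{-\phi}<\infty$. Then there is $v\in L^2_{\mathrm{loc}}(U)$ with $\bar\partial v=\alpha$ and*
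$$\int_U\frac{|v|^2e^{-\phi}}{(1+|z|^2+|w|^2)^2}\le\int_U|\alpha|^2e^{-\phi}.$$
2. *(Matrix Fejér–Riesz theorem [19, Chapter 6].) A matrix trigonometric polynomial that is positive definite on $\partial\mathbb D$ equals $S^*S$ there, for some matrix polynomial $S$ that is invertible on $\overline{\mathbb D}$.*

The first step is a variant of the approximation of currents by divisors in [8]. We give a complete proof of the form that we need.

**Proposition 3.2.** *Let $V'\Subset V$ be open discs, let $0<\rho<1$, and let $(\mu_z)_{z\in V}$ be an analytic family supported in $\{|\zeta|\le\rho\}$. There is an integer $m$ with the following property. For every $N>m$ there is a monic polynomial $P(z,\cdot)$ of degree $N$, with coefficients holomorphic on $V'$, whose roots $\lambda_1(z),\dots,\lambda_N(z)$ lie in $\mathbb D$ and satisfy*
$$\Bigl|\frac1N\sum_{l=1}^Nf(\lambda_l(z))-\int f\,d\mu_z\Bigr|\le\frac{2m\max_{\overline{\mathbb D}}|f|+\max_{\overline{\mathbb D}}|f'|}N\tag{3.1}$$
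*for all $z\in V'$ and all $f$ holomorphic near $\overline{\mathbb D}$.*

*Proof.* By Proposition 2.6(2) and (2.1), the function
$$h(z,w)=w\exp\Bigl(-\sum_{j\ge1}\frac{m_j(z)}{jw^j}\Bigr)$$
is holomorphic and zero-free on $V\times\{|w|>\rho\}$. It satisfies
$$|h|=e^u\qquad\text{and}\qquad\frac{\partial_wh}h=\int\frac{d\mu_z(\zeta)}{w-\zeta}.$$
Fix $\rho<\rho_1<\rho_2<\rho_3<1$ and a smooth function $\chi(w)$ equal to $0$ for $|w|\le\rho_1$ and to $1$ for $|w|\ge\rho_2$. For integers $N>m\ge1$, set
$$g=w^mh^{N-m},\qquad\phi=2(N-m)u+2m\log\max\{|w|,\rho_3\}.$$
The weight $\phi$ is plurisubharmonic on $V\times\mathbb C$, and $\chi g$ extends by zero to a smooth function there. The closed form $\alpha=\bar\partial(\chi g)=g\,\bar\partial\chi$ is supported in $\{\rho_1\le|w|\le\rho_2\}$, where $|g|^2e^{-\phi}=(|w|/\rho_3)^{2m}$. Hence
$$\int_{V\times\mathbb C}|\alpha|^2e^{-\phi}\le C(\rho_2/\rho_3)^{2m}.$$
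In this proof, constants $C$ do not depend on $m$ or $N$.

Let $v$ be given by Lemma 3.1(1). Then $P_0=\chi g-v$ is holomorphic on $V\times\mathbb C$. For $|w|>\rho_3$ we have $e^{-\phi}=|g|^{-2}$. The holomorphic function $E=1-P_0/g=v/g$ therefore satisfies
$$\int_{V\times\{|w|>\rho_3\}}\frac{|E|^2}{(1+|w|^2)^2}\le C(\rho_2/\rho_3)^{2m}.$$
In the coordinate $\omega=1/w$, this bounds the unweighted $L^2$ norm of $E$ on $V\times\{0<|\omega|<1/\rho_3\}$. Square integrability excludes negative powers of $\omega$ from the Laurent expansion, so $E$ extends holomorphically to $\omega=0$. By the mean value inequality, we can fix $m$, independently of $N$, so large that
$$|E(z,w)|\le\tfrac12\qquad(z\in V',\ 1\le|w|\le\infty).$$

For $z\in V'$, the entire function $P_0(z,\cdot)$ equals $g(1-E)$ on $\{|w|\ge1\}$. It has no zeros there, and $P_0(z,w)/w^N\to1-E(z,\infty)\ne0$ as $w\to\infty$. Thus $P=P_0/(1-E(z,\infty))$ is a monic polynomial of degree $N$ in $w$, with holomorphic coefficients and roots in $\mathbb D$. The argument principle and an integration by parts give
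$$\sum_lf(\lambda_l(z))=(N-m)\int f\,d\mu_z+mf(0)-\frac1{2\pi i}\oint_{|w|=1}f'\log(1-E)\,dw.$$
Since $|\log(1-E)|\le\log2<1$, we obtain (3.1). ∎

The second step converts a bound on roots into a bound on norms. The idea of doing so by an analytic similarity goes back to Bercovici, Foias, and Tannenbaum [2].

**Proposition 3.3.** *Let $V''$ be an open disc. Let $P(z,\cdot)$ be a monic polynomial of degree $N$ whose coefficients are holomorphic near $\overline{V''}$ and whose roots lie in $\mathbb D$. Then there is a holomorphic $F\colon V''\to\mathbb C^{N\times N}$ with $\|F(z)\|\le1$ and $\det(w-F(z))=P(z,w)$.*

*Proof.* We may assume that $V''=\mathbb D$. Let $C(z)$ be the companion matrix of $P(z,\cdot)$. By compactness, its spectral radius is less than some $r<1$ on $\overline{\mathbb D}$. Cauchy's formula on $\{|w|=r\}$ shows that $C^j\to0$ uniformly there. Choose $J$ with $\|C^J\|<1$ on $\partial\mathbb D$, and set $Q=\sum_{j=0}^{J-1}(C^j)^*C^j$. On $\partial\mathbb D$,
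$$Q\succ0\qquad\text{and}\qquad Q-C^*QC=I-(C^J)^*C^J\succ0.$$
The inequalities $Q\succ0$ and $Q-C^*QC\succ0$ persist when $Q$ is replaced by a sufficiently close Hermitian trigonometric polynomial. Factor the latter as $S^*S$ by Lemma 3.1(2), and set $F=SCS^{-1}$. Then $F^*F\prec I$ on $\partial\mathbb D$, and the maximum principle gives $\|F\|\le1$ on $\mathbb D$. ∎

A *Herglotz function* is a holomorphic matrix function $H$ on $\mathbb C_+$ with $\operatorname{Im}H\succeq0$. Let $\mathcal F$ consist of the function $\zeta\mapsto\zeta$ and the functions $\zeta\mapsto(\zeta+w)^{-1}$, $w\in\mathbb C_+$.

**Proposition 3.4.** *Let $(\nu_z)_{z\in\mathbb C_+}$ be an analytic family. Suppose that, as $z$ ranges over a compact subset of $\mathbb C_+$, the supports remain in a compact subset of $\mathbb C_+$. Then there are Herglotz functions $H_n$ such that*
$$\operatorname{tr}f(H_n(z))\to\int f\,d\nu_z\qquad(z\in\mathbb C_+,\ f\in\mathcal F).$$

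*Proof.* Let $c(z)=(z-i)/(z+i)$. For $n\ge2$, set $\theta_n(z)=c^{-1}\bigl((1-1/n)c(z)\bigr)$. The image $V''=\theta_n(\mathbb C_+)$ is a disc, and we can choose discs $V''\Subset V'\Subset V\Subset\mathbb C_+$.

The discs $\{|\zeta-ia|<a\}$ increase to $\mathbb C_+$ as $a\to\infty$. Hence there are $0<b<a$ and $0<\rho<1$ such that $\nu_z$ is supported in $\{|\zeta-ia|\le\rho b\}$ for all $z\in V$. The functions $\lambda\mapsto f(ia+b\lambda)$, $f\in\mathcal F$, and their derivatives are uniformly bounded on $\overline{\mathbb D}$.

Apply Proposition 3.2 to the images of $\nu_z$ under $\zeta\mapsto(\zeta-ia)/b$, taking $N$ so large that the bound (3.1) is at most $1/n$ for all these functions. Let $F$ be given by Proposition 3.3, and set $H_n=ia+b\,F\circ\theta_n$. Then $\operatorname{Im}H_n\succeq(a-b)I$ and
$$\Bigl|\operatorname{tr}f(H_n(z))-\int f\,d\nu_{\theta_n(z)}\Bigr|\le\frac1n.$$
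Since $\theta_n(z)\to z$, Proposition 2.6(2) finishes the proof. ∎

## 4 Spectra of pencils and operator polynomials

We first characterize the spectra that occur along polynomial curves. We then show that matrix approximation breaks down on three-dimensional subspaces.

### 4.1 The Lax conjecture in infinite degree

Let $\widehat{\mathbb R}=\mathbb R\cup\{\infty\}$, and set
$$\kappa(x,z)=\frac{1+xz}{x-z}=\frac{1+x^2}{x-z}-x,\qquad\kappa(\infty,z)=z.$$
Every Herglotz function has the Nevanlinna representation
$$H(z)=S+\int_{\widehat{\mathbb R}}\kappa(x,z)\,d\Sigma(x),\tag{4.1}$$
where $S$ is Hermitian and $\Sigma$ is a finite measure with positive semidefinite values [9]. Positivity of $\Sigma$ lets the trace of $H$ control $H$ itself, independently of the dimension.

**Lemma 4.1.** *Let $x_1,\dots,x_k\in\widehat{\mathbb R}$ be distinct. Let $H_n$ be Herglotz functions such that $\operatorname{tr}H_n$ converges pointwise to $\beta_0+\sum_l\beta_l\kappa(x_l,\cdot)$, with $\beta_0,\dots,\beta_k$ real. Then there are Hermitian matrices $S_n$ and matrices $B_{l,n}\succeq0$, with $\sup_{l,n}\operatorname{tr}B_{l,n}<\infty$, such that*
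$$\Bigl\|H_n(z)-S_n-\sum_{l=1}^k\kappa(x_l,z)B_{l,n}\Bigr\|_1\to0\qquad(z\in\mathbb C_+).$$

*Proof.* Represent $H_n$ by $S_n$ and $\Sigma_n$ as in (4.1), and set $\sigma_n=\operatorname{tr}\Sigma_n$. Since $\kappa(\cdot,i)=i$, the mass of $\sigma_n$ is $\operatorname{Im}\operatorname{tr}H_n(i)$, which is bounded. The kernel $\operatorname{Im}\kappa$ is the Poisson kernel of the disc, transported to $\mathbb C_+$, and a finite signed measure is determined by its Poisson integral. Every weak cluster point of $(\sigma_n)$ therefore equals $\sum_{l\ge1}\beta_l\delta_{x_l}$, and so $\sigma_n$ converges weakly to this measure.

Choose a continuous partition of unity $(\chi_l)_{1\le l\le k}$ on $\widehat{\mathbb R}$ with $\chi_l(x_l)=1$, and set $B_{l,n}=\int\chi_l\,d\Sigma_n$. The norm in question is at most
$$\int\Bigl|\kappa(x,z)-\sum_l\chi_l(x)\kappa(x_l,z)\Bigr|\,d\sigma_n(x).$$
The integrand is continuous on $\widehat{\mathbb R}$ and vanishes at $x_1,\dots,x_k$. Hence the integral tends to zero. ∎

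Here is the main result of the paper.

**Theorem 4.2.** *Let $k\ge1$, and let $(\mu_t)_{t\in\mathbb R}$ be probability measures on $\mathbb R$. The following are equivalent:*

1. *There are self-adjoint elements $X_0,\dots,X_k$ of a tracial algebra such that $\sum_jt^jX_j$ has distribution $\mu_t$ for every $t\in\mathbb R$.*
2. *The family $(\mu_t)_{t\in\mathbb R}$ extends to a hyperbolic family of order $k$.*
3. *There are real symmetric $N_n\times N_n$ matrices $A_{0,n},\dots,A_{k,n}$, uniformly bounded in norm, such that the distribution of $\sum_jt^jA_{j,n}$ converges weakly to $\mu_t$ for every $t\in\mathbb R$.*
4. *Statement (1) holds in a matrix ultraproduct.*

*Proof.* The implication (4)⇒(1) is trivial, and (1)⇒(2) is Example 2.5. For (3)⇒(4), let $X_j$ be the class of $(A_{j,n})_n$ in the ultraproduct and compare moments. We prove (2)⇒(3) in four steps.

*Step 1: moving the supports into $\mathbb C_+$.* Choose distinct real numbers $x_1,\dots,x_{k-1}$, put $x_k=\infty$, and set
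$$q(z)=\prod_{l<k}(z-x_l),\qquad\eta(z)=z+\sum_{l<k}\frac1{x_l-z}.$$
For a pencil, these are simply $q=1$ and $\eta(z)=z$. By partial fractions,
$$\operatorname{span}_{\mathbb R}\{1,\kappa(x_1,\cdot),\dots,\kappa(x_k,\cdot)\}=\{p/q:\ p\in\mathbb R[z],\ \deg p\le k\},\tag{4.2}$$
and this space contains $\eta$.

Let $y=\operatorname{Im}z>0$ and $\zeta\in\operatorname{supp}\mu_z$. Since $q$ is real, $|\operatorname{Im}q(z)|\le C_1y(1+|z|)^{k-2}$. Property [B] and Proposition 2.7 then give
$$\bigl|\operatorname{Im}\bigl(\zeta\,\overline{q(z)}\bigr)\bigr|\le|\operatorname{Im}\zeta|\,|q(z)|+|\zeta|\,|\operatorname{Im}q(z)|\le C_2\,y\,(1+|z|)^{2k-2}.$$
On the other hand,
$$|q(z)|^2\operatorname{Im}\eta(z)=y\,|q(z)|^2\Bigl(1+\sum_{l<k}|z-x_l|^{-2}\Bigr)\ge c\,y\,(1+|z|)^{2k-2}$$
with $c>0$, because the roots of $q$ are simple. For $K=1+C_2/c$, we obtain
$$\operatorname{Im}\bigl(\zeta/q(z)+K\eta(z)\bigr)\ge\operatorname{Im}\eta(z)\ge y.$$
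Let $\nu_z$ be the image of $\mu_z$ under $\zeta\mapsto\zeta/q(z)+K\eta(z)$. By Proposition 2.6(1), this is an analytic family on $\{q\ne0\}$. Its restriction to $\mathbb C_+$ satisfies the hypothesis of Proposition 3.4, which provides Herglotz functions $H_n$.

*Step 2: replacing $H_n$ by a rational function.* The mean $m_1(z)=\int\zeta\,d\mu_z$ is entire, real on $\mathbb R$, and bounded by $R(1+|z|)^k$. It is thus a real polynomial of degree at most $k$. Consequently,
$$\lim_n\operatorname{tr}H_n=m_1/q+K\eta$$
belongs to the space (4.2). Lemma 4.1 yields functions
$$G_n(z)=S_n+\sum_l\kappa(x_l,z)B_{l,n}$$
with $\|H_n(z)-G_n(z)\|_1\to0$ on $\mathbb C_+$ and $\beta=\sup_{l,n}\|B_{l,n}\|_1<\infty$.

*Step 3: passing to the real axis.* Fix $t\in\mathbb R$ with $q(t)\ne0$, so that $G_n(t)$ is Hermitian. If $\operatorname{Im}T\succeq0$ and $w\in\mathbb C_+$, then $\|(T+w)^{-1}\|\le1/\operatorname{Im}w$. The resolvent identity therefore gives, for $z,w\in\mathbb C_+$,
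$$\bigl|\operatorname{tr}(G_n(t)+w)^{-1}-\operatorname{tr}(H_n(z)+w)^{-1}\bigr|\le\frac{\|G_n(t)-H_n(z)\|_1}{(\operatorname{Im}w)^2}.$$
It follows that
$$\limsup_n\Bigl|\operatorname{tr}(G_n(t)+w)^{-1}-\int\frac{d\nu_z(\zeta)}{\zeta+w}\Bigr|\le\frac\beta{(\operatorname{Im}w)^2}\sum_l|\kappa(x_l,t)-\kappa(x_l,z)|.$$
For all sufficiently large $|w|$, the integral is continuous at $z=t$ by Proposition 2.6(2). Letting $z\to t$, we find
$$\operatorname{tr}(G_n(t)+w)^{-1}\to\int\frac{d\nu_t(\zeta)}{\zeta+w}$$
for $w$ in a nonempty open subset of $\mathbb C_+$. By uniqueness for the Stieltjes transform, every vague cluster point of the distributions of $G_n(t)$ equals $\nu_t$. As $\nu_t$ is a probability measure, these distributions converge weakly to it.

By (4.2),
$$L_n(t)=q(t)\bigl(G_n(t)-K\eta(t)I\bigr)$$
is a polynomial of degree at most $k$ with Hermitian coefficients. Its distribution converges weakly to $\mu_t$ whenever $q(t)\ne0$.

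*Step 4: bounding the coefficients.* Let $N_n$ be the size of $L_n$. Fix distinct real numbers $t_0,\dots,t_k$ that are not roots of $q$, and choose $M$ such that every $\mu_{t_j}$ is supported in $(-M,M)$. Replace by zero the eigenvalues of $L_n(t_j)$ that lie outside $(-M,M)$. The rank of this change, divided by $N_n$, tends to zero.

Let $\widetilde L_n$ be the polynomial of degree at most $k$ that interpolates the modified matrices. By Lagrange's formula, its coefficients are Hermitian and uniformly bounded, and
$$\operatorname{rank}\bigl(\widetilde L_n(t)-L_n(t)\bigr)/N_n\to0\qquad(t\in\mathbb R).$$
By interlacing, this ratio bounds the difference of the two cumulative distribution functions. The distribution of $\widetilde L_n(t)$ thus converges to $\mu_t$ whenever $q(t)\ne0$.

For each $j$, the functions $t\mapsto\operatorname{tr}\widetilde L_n(t)^j$ are locally equicontinuous, and the $j$th moment of $\mu_t$ is continuous in $t$. The convergence therefore holds at the roots of $q$ as well. Finally, replace each Hermitian coefficient $A+iB$, where $A$ and $B$ are real, by
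$$\begin{pmatrix}A&-B\\B&A\end{pmatrix}.$$
This real-linear operation produces real symmetric matrices and preserves distributions. ∎

**Corollary 4.3.** *Every pair $(X,Y)$ of self-adjoint elements of a tracial algebra is spectrally matricial. More precisely, there are real symmetric matrices $A_n$ and $B_n$, with eigenvalues in the convex hulls of the spectra of $X$ and $Y$ respectively, such that*
$$\max_{s^2+t^2\le1}\bigl\|\gamma(sA_n+tB_n)-\gamma(sX+tY)\bigr\|_{L^p(0,1)}\to0\qquad(1\le p<\infty).\tag{4.3}$$
*For arbitrary $X,Y\in\mathcal M$, there are uniformly bounded real symmetric $A_n,B_n$ such that $\gamma(|sA_n+tB_n|)\to\gamma(|sX+tY|)$ in the same sense.*

*Proof.* Apply (1)⇒(3) with $k=1$. The forms $\operatorname{tr}(sA_n+tB_n)^j$ of degree $j$ converge to $\operatorname{tr}(sX+tY)^j$ on the line $s=1$, hence everywhere. Clipping the eigenvalues of $A_n$ and $B_n$ to the stated intervals changes these matrices by $o(1)$ in $\|\cdot\|_2$, so it does not affect the limits of the moments.

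Weak convergence of distributions implies almost everywhere convergence of the functions $\gamma(sA_n+tB_n)$. These are uniformly bounded, so they converge in $L^p$. They are also uniformly Lipschitz in $(s,t)$ by Weyl's perturbation inequality, which gives (4.3).

For the last assertion, replace each $T\in\mathcal M$ by the self-adjoint element $\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$ of $M_2(\mathcal M)$. This is real-linear in $T$, and its modulus has the same distribution as $|T|$. ∎

**Remark 4.4.** These results relate to earlier work as follows.

1. For the families of Example 2.4, statement (3) holds with a constant sequence of $N\times N$ matrices, by [13] for $k=1$ and by [11] in general. Those proofs work on the algebraic curve $\{p=0\}$, which is not available for a general hyperbolic family. We do not use these theorems, and we do not recover their exact form.
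2. Collins and Dykema [7] showed that the analogue of Corollary 4.3 for the operators $a\otimes X+b\otimes Y$, with Hermitian matrix coefficients $a$ and $b$, is equivalent to Connes' embedding problem. By [15], that analogue is false.

### 4.2 Three operators

The implication (1)⇒(4) would be automatic if Connes' problem had a positive answer. We now show that three operators, with scalar coefficients, already carry the full strength of that problem. That the spectra of a pencil can enforce algebraic relations is familiar from work of Netzer and Thom [18]. Here we enforce the relations of a group.

**Proposition 4.5.** *Suppose that every triple of self-adjoint elements of every tracial algebra is spectrally matricial. Let $F$ be a finite set of unitaries in a tracial algebra $\mathcal M$. Then there are unitaries $(U_g)_{g\in F}$ in a matrix ultraproduct such that $\operatorname{Re}\operatorname{tr}U_g=\operatorname{Re}\operatorname{tr}g$ for all $g\in F$, and $U_gU_{g'}U_{g''}=1$ whenever $g,g',g''\in F$ satisfy $gg'g''=1$.*

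*Proof. Step 1: a labeled graph.* We construct a finite simple graph whose oriented edges carry unitaries of $\mathcal M$. Reversing an edge replaces its label by the adjoint. A triangle is called *flat* if the product of the labels around it is $1$.

Start with a vertex $o$. For each $g\in F$, add vertices $x_g,y_g$ and the triangle $o\to x_g\to y_g\to o$, with labels $g,1,1$.

For each relation $gg'g''=1$, going around the three corresponding triangles gives a closed walk $o=v_0,v_1,\dots,v_9=o$. We read indices modulo $9$. Any three consecutive vertices of the walk are distinct. Let $\pi_j$ be the product of its first $j$ labels, so that $\pi_0=\pi_9=1$. For this relation, add new vertices $c_1,\dots,c_9,e$ and the edges
$$c_j\xrightarrow{\ \pi_{j-1}\ }v_{j-1},\qquad c_j\xrightarrow{\ \pi_j\ }v_j,\qquad c_j\xrightarrow{\ 1\ }c_{j+1},\qquad e\xrightarrow{\ 1\ }c_j.$$
The triangles of the graph that contain a vertex of type $c$ are exactly
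$$\{c_j,v_{j-1},v_j\},\qquad\{c_j,c_{j+1},v_j\},\qquad\{e,c_j,c_{j+1}\},\tag{4.4}$$
and all of them are flat. The only other triangles are the $\{o,x_g,y_g\}$.

*Step 2: a triple and its model.* Work in the tracial algebra of matrices over $\mathcal M$ indexed by the vertices. Let $P_v$ be the diagonal projections. Let $Z$ be the self-adjoint matrix of labels, with zero entries where there is no edge. Choose distinct real numbers $a_v$, and set
$$X=\sum_va_vP_v,\qquad Y=X^2.$$
By hypothesis, some matrix ultraproduct $\mathcal N$ contains self-adjoint $X',Y',Z'$ whose real linear combinations have the same distributions as those of $X,Y,Z$. In particular, $X'=\sum_va_vP'_v$, where the spectral projections satisfy $\operatorname{tr}P'_v=\operatorname{tr}P_v$.

The coefficient of $s^2t$ in $\operatorname{tr}(sX'+tY')^3$ is $3\operatorname{tr}(X'^2Y')$. Hence
$$\|Y'-X'^2\|_2^2=\operatorname{tr}Y'^2-2\operatorname{tr}(X'^2Y')+\operatorname{tr}X'^4=\|Y-X^2\|_2^2=0.$$
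Thus $f(X)-rZ$ and $f(X')-rZ'$ have the same distribution for every real $r$ and every real polynomial $f$ of degree at most two. Suppose that $f$ is positive at all the $a_v$. Comparing Taylor coefficients of $\operatorname{tr}\log(f(X)-rZ)$ at $r=0$ gives
$$\operatorname{tr}\bigl(f(X')^{-1}Z'\bigr)^d=\operatorname{tr}\bigl(f(X)^{-1}Z\bigr)^d\qquad(d\ge1).\tag{4.5}$$
Both sides are rational in the coefficients of $f$. So (4.5) holds whenever $f$ vanishes at none of the $a_v$.

*Step 3: recovering the edges.* Write $Z'_{vw}=P'_vZ'P'_w$. For $f(x)=(x-a_v)^2+\varepsilon$, we have $\varepsilon f(X')^{-1}\to P'_v$ as $\varepsilon\to0$, and likewise for $X$. Then (4.5) with $d=2$ gives $Z'_{vv}=0$.

For $v\ne w$ and $f(x)=(x-a_v)(x-a_w)+\varepsilon$, we have $\varepsilon f(X')^{-1}\to P'_v+P'_w$. Set $T=Z'_{vw}Z'_{wv}$, and use (4.5) with $d=2$ and $d=4$. If $vw$ is not an edge, we obtain $\operatorname{tr}T=0$, so $Z'_{vw}=0$. If it is an edge, we obtain $\operatorname{tr}T=\operatorname{tr}T^2=\operatorname{tr}P'_v$, so $\|T-P'_v\|_2=0$. For each edge, $Z'_{vw}$ is therefore a partial isometry with initial projection $P'_w$ and final projection $P'_v$.

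*Step 4: recovering the triangles.* Take $f(x)=(x-a_v)^2+\varepsilon$ and $d=3$ in (4.5), multiply by $\varepsilon$, and let $\varepsilon\to0$. Since the diagonal blocks vanish, the sum
$$\sum_{\{v,w,w'\}}\frac{\operatorname{Re}\operatorname{tr}(Z'_{vw}Z'_{ww'}Z'_{w'v})}{(a_w-a_v)^2(a_{w'}-a_v)^2}\tag{4.6}$$
over the triangles through $v$ equals the corresponding sum for $Z$.

Each product in (4.6) is a unitary of $P'_v\mathcal NP'_v$. The real part of its trace is at most $\operatorname{tr}P'_v$, with equality only if the product is $P'_v$. For $v=c_j$, every term of the sum for $Z$ attains this bound. The same must then hold for $Z'$. Hence $Z'_{vw}Z'_{ww'}=Z'_{vw'}$ for every ordering $v,w,w'$ of a triangle in (4.4).

Define unitaries of the corner $P'_o\mathcal NP'_o$ by
$$U_g=Z'_{ox_g}Z'_{x_gy_g}Z'_{y_go}.$$
In (4.6) with $v=x_g$, all terms except that of $\{o,x_g,y_g\}$ agree with their counterparts for $Z$. So does the remaining one, which gives $\operatorname{Re}\operatorname{tr}U_g=\operatorname{Re}\operatorname{tr}g$ for the normalized trace of the corner.

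Finally, consider a relation $gg'g''=1$, and set $T_j=Z'_{ec_j}Z'_{c_jv_j}$. The triangles (4.4) give
$$T_j=Z'_{ec_{j+1}}Z'_{c_{j+1}v_j}\qquad\text{and}\qquad T_jZ'_{v_jv_{j+1}}=T_{j+1}.$$
After nine steps, $T_0U_gU_{g'}U_{g''}=T_0$. Since $T_0^*T_0=P'_o$, the relation holds in the corner. ∎

**Theorem 4.6.** *There is a triple of self-adjoint elements of a tracial algebra that is not spectrally matricial.*

*Proof.* By [15], some $\mathrm{II}_1$ factor $\mathcal M$ with separable predual has no trace-preserving embedding into a matrix ultraproduct. Let $G$ be a countable group of unitaries that generates $\mathcal M$.

Suppose that the theorem is false, and apply Proposition 4.5 to finite sets $F_n$ increasing to $G$. For each $n$, choose unitary matrices that satisfy its conclusions for $F_n$ to within $1/n$, the relations being measured in $\|\cdot\|_2$. In the ultraproduct of these matrix algebras, we obtain unitaries $\pi(g)$, $g\in G$, that satisfy the conclusions exactly. Since $\operatorname{Re}\operatorname{tr}\pi(1)=1$, we have $\pi(1)=1$, and so $\pi$ is a homomorphism. Adding its entrywise conjugate gives a representation $\varrho$ in a matrix ultraproduct with
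$$\operatorname{tr}\varrho(g)=\operatorname{Re}\operatorname{tr}g\qquad(g\in G).$$

The representation $g\mapsto g\oplus\bar g$ in $\mathcal M\oplus\overline{\mathcal M}$, where $\overline{\mathcal M}$ is the conjugate algebra and the two traces are averaged, has the same character. The von Neumann algebra that it generates is therefore isomorphic to $\varrho(G)''$. This algebra projects normally onto $\mathcal M$, so $\mathcal M$ is isomorphic to a direct summand of $\varrho(G)''$. Thus $\mathcal M$ embeds into a corner of a matrix ultraproduct. The embedding preserves the normalized trace because $\mathcal M$ is a factor. This is a contradiction. ∎

## 5 Beyond Lidskiĭ's theorem

Corollary 4.3 removes the need to generalize perturbation inequalities one at a time. Fix $1\le p<\infty$. For self-adjoint $X$ and $Y$, set
$$\Gamma_{X,Y}\colon\mathbb R^2\to L^p(0,1)\colon(s,t)\mapsto\gamma(sX+tY).$$
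We equip the space of continuous mappings $\mathbb R^2\to L^p(0,1)$ with locally uniform convergence.

**Theorem 5.1.** *Let $\mathcal C$ be a closed subset of this space. The following are equivalent:*

1. *$\Gamma_{A,B}\in\mathcal C$ for all pairs of real symmetric matrices, of all sizes.*
2. *$\Gamma_{X,Y}\in\mathcal C$ for all self-adjoint pairs in every tracial algebra.*
3. *$\Gamma_{X,Y}\in\mathcal C$ for all self-adjoint pairs in some $\mathrm{II}_1$ factor.*

*The equivalence persists if the spectra of the two elements are confined to given closed intervals.*

*Proof.* Corollary 4.3 gives (1)⇒(2), and (2)⇒(3) is trivial. A $\mathrm{II}_1$ factor contains a unital copy of every matrix algebra, which gives (3)⇒(1). ∎

We apply this to the following two theorems of Heinävaara [12], in which $A$ and $B$ are Hermitian matrices.

- If $B\succeq0$ and $f$ is smooth with $f^{(j)}\ge0$, then $t\mapsto\operatorname{tr}f(A+tB)$ has a nonnegative $j$th derivative. The case $f=\exp$ is Stahl's theorem [20].
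- The real span of $A$ and $B$, with the Schatten $p$-norm, is isometric to a subspace of a commutative $L^p$ space.

**Corollary 5.2.** *Let $\mathcal M$ be a tracial algebra.*

1. *Let $X,Y\in\mathcal M$ be self-adjoint with $Y\succeq0$, and let $f$ be smooth with $f^{(j)}\ge0$. Then the $j$th distributional derivative of $t\mapsto\operatorname{tr}f(X+tY)$ is nonnegative. In particular, $t\mapsto\operatorname{tr}e^{X-tY}$ is completely monotone.*
2. *Every two-dimensional real subspace of $L^p(\mathcal M)$ is isometric to a subspace of a commutative $L^p$ space. In particular, Hanner's inequalities hold in $L^p(\mathcal M)$.*

*Proof.* (1): By Corollary 4.3, the function is a locally uniform limit of functions $t\mapsto\operatorname{tr}f(A_n+tB_n)$ with $B_n\succeq0$.

(2): Consider the functions on $\mathbb R^2$ of the form $(s,t)\mapsto\int|sa+tb|^p\,d\sigma(a,b)$, where $\sigma$ is a finite positive measure on the unit circle. This class is closed under finite pointwise limits, because the values at $(1,0)$ and $(0,1)$ control the mass of $\sigma$. By Heinävaara's theorem, it contains $\|sA+tB\|_p^p$ for real symmetric $A,B$. By the last assertion of Corollary 4.3, it contains $\|sX+tY\|_p^p$ for all $X,Y\in\mathcal M$. Density extends this to $X,Y\in L^p(\mathcal M)$. ∎

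The transfer also gives information about matrices. Klep and Schweighofer [16] proved that a symmetric noncommutative polynomial has nonnegative trace at all self-adjoint contractions in all $\mathrm{II}_1$ factors if and only if it admits the certificates below. They also showed that the sufficiency of testing on matrices, for all polynomials, is equivalent to Connes' problem. So it fails in general, but it holds for the polynomials that arise from pencils.

**Corollary 5.3.** *Let $f$ be a real linear combination of powers $(sx+ty)^j$, where $s,t\in\mathbb R$ and $x,y$ are noncommuting self-adjoint variables. Then $\operatorname{tr}f(A,B)\ge0$ for all real symmetric contractions $A,B$ if and only if, for every $\varepsilon>0$, the polynomial $f+\varepsilon$ is a sum of commutators and of terms*
$$g^*g,\qquad g^*(1-x^2)g,\qquad g^*(1-y^2)g\qquad(g\in\mathbb C\langle x,y\rangle).$$

*Proof.* By Corollary 4.3, the inequality holds for real symmetric contractions if and only if it holds for self-adjoint contractions in all $\mathrm{II}_1$ factors. Now apply [16]. ∎

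**Remark 5.4.** Theorem 5.1 has the following further instances.

1. Lidskiĭ's theorem takes the known form
$$\int_E\bigl(\gamma(X+Y)-\gamma(X)\bigr)\le\int_0^{|E|}\gamma(Y)\qquad(E\subset(0,1)\text{ measurable}).$$
It is the infinite-rank counterpart of the perturbation theorem of [6].
2. Bercovici and Li [3] proved the integral form of Horn's inequalities in factors that embed into an ultrapower of the hyperfinite factor. These are closed conditions on $\gamma(X)$, $\gamma(Y)$, and $\gamma(X+Y)$. Hence they hold in every tracial algebra. This recovers the eigenvalue theorem of [1] without any Schubert calculus in the algebra.
3. Let $\varphi\colon L^p(0,1)\to\mathbb R$ be continuous. Suppose that the finite differences of a given order of $\varphi\circ\gamma$ in a direction $Y$ are bounded, above or below, by a continuous function of $\|Y\|_p$, for real symmetric matrices of all sizes. Then the same bound holds in every tracial algebra. Moduli of convexity and smoothness of spectral functions thus transfer without loss.

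## 6 Conclusion

We have characterized the spectra of self-adjoint operator pencils and polynomials in tracial von Neumann algebras. They are the real restrictions of hyperbolic families, and they are the limits of spectra of real symmetric matrix polynomials of the same degree. Along lines, the spectral decomposition systems of all $\mathrm{II}_1$ factors therefore obey the same closed relations as symmetric matrices, Lidskiĭ's theorem being one of them. On three-dimensional subspaces, matrix approximation fails.

Two questions are left open. Theorem 4.2 realizes a hyperbolic family exactly in a matrix ultraproduct, but only approximately in a prescribed $\mathrm{II}_1$ factor, and we do not know whether an exact realization always exists in the hyperfinite factor. It would also be useful to determine the smallest matrix size that achieves a given accuracy in (4.3), since this measures the cost of reducing a spectral optimization problem in two operators to a finite-dimensional one.
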